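# Conforming Nonobtuse Triangulations of Polyhedra in Any Dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every polyhedron, in any dimension, has a conforming triangulation into path simplices, and hence one without obtuse dihedral angles. It can be chosen to refine a given grid, and for shape regular quasi-uniform grids the number of elements grows only by a bounded factor. Existence also holds in spherical and hyperbolic geometry. The construction rests on a global ordering of the vertices, which turns right angles into a condition that is stable under perturbation.

## 1. Introduction

Linear finite elements for the Laplacian obey a discrete maximum principle when the grid is conforming (face-to-face) and nonobtuse, that is, when no dihedral angle exceeds $\pi/2$ [9]. The basic nonobtuse element is the path simplex, or orthoscheme, which is spanned by a path of mutually orthogonal edges. The survey [5] describes such grids and their uses. Acute angles are too much to ask for, since the $d$-cube has no acute triangulation for $d\ge4$ [15].

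The difficulty is to find such a grid for a given domain. This is solved for polygons and polyhedral surfaces [7, 2, 4]. In higher dimensions, the published constructions known to us cover point sets without prescribed faces [3] and special polyhedra, such as tetrahedra with a suitable center [16]. Whether all polyhedra in all dimensions have conforming nonobtuse triangulations has remained open. Even without conformity, dissecting a simplex into path simplices is a conjecture of Hadwiger [14], with published proofs for $d\le5$ [20]. Recent work in general dimension uses signed decompositions instead [17].

We prove that **every polyhedron of any dimension has a conforming triangulation into path simplices** (Corollary 4.1). Interior interfaces may be prescribed, and the result holds for arbitrary piecewise flat complexes.

The idea comes from Alkämper, Gaspoz and Klöfkorn [1]. They replace the rigid matching condition of Newest Vertex Bisection (NVB) by a weak one. They meet it by sorting every simplex according to a single ordering of all vertices, so that element-wise constructions agree on shared faces.

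We treat right angles in the same way. Our weak condition asks for vertex weights such that every simplex contains its weighted circumcenter. It survives perturbations, and one subdivision converts it into exact right angles. A global ordering provides the weights (Lemma 2.7), a transition layer between different grids (Lemma 2.9), and conforming grids on products (Lemma 2.17). We then cut the domain along a Morse function into pieces close to products and use induction on the dimension.

Several other tools are borrowed.

- Orderings with boundedly many ranks are used in [10], and the triangulation of products of ordered simplices is classical [12].
- Weighted centers, and subdivision at centers, appear in [13, 16, 21].
- Our layer joins a complex to its orthogonal dual, as do Broadie's antiprisms [6] and Edelsbrunner's mixed complex [11].
- Lemma 2.14 adapts the chart-by-chart overlay of triangulations from [19, 8].

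## 2. Centering Condition

### 2.1. Introduction

**Definition 2.1 (Regular Complex).** A *complex* is a finite-dimensional simplicial complex with edge lengths that make each simplex a nondegenerate Euclidean simplex. It may be infinite or disconnected, and it need not lie in any $\mathbb R^n$. It is *$\theta$-regular* if all edges have length at most $1/\theta$, all heights are at least $\theta$, and each vertex lies in at most $1/\theta$ simplices. It is *regular* if this holds for some $\theta>0$.

Simplices may have any dimension. Subdivisions are always simplicial complexes, hence conforming.

**Definition 2.2 (Ordered Path Complex).** The simplex $[z_0,\dots,z_m]$ is a *path simplex* if its *legs* $e_i=z_i-z_{i-1}$ are pairwise orthogonal. A *ranking* is a map $r$ from the vertices to a finite set $\{0,\dots,N\}$ that is injective on every simplex. An *ordered path complex* is a ranked complex in which every simplex, sorted by increasing rank, is a path simplex.

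**Example 2.3 (Coordinates in a path simplex).** The point $z=z_0+\sum t_ie_i$ has barycentric coordinates

$$1-t_1,\quad t_1-t_2,\quad\dots,\quad t_{m-1}-t_m,\quad t_m, \tag{2.1}$$

and

$$|z-z_i|^2-|z-z_{i-1}|^2=(1-2t_i)|e_i|^2. \tag{2.2}$$

The gradients of the $t_i$ are orthogonal. Hence the gradients of two different barycentric coordinates have nonpositive product, which means that path simplices are nonobtuse. Their faces are path simplices in the inherited order.

Let $w$ be a real weight on the vertices. The *center* $c_T$ of a simplex $T$ is the unique point of its affine hull at which $|c_T-v|^2-w(v)$ takes the same value $R_T$ for all vertices $v$ of $T$. By Pythagoras, for every face $F$ of $T$,

$$c_T-c_F\perp F,\qquad R_T=R_F+|c_T-c_F|^2. \tag{2.3}$$

**Definition 2.4 (Centering Condition).** A weighted complex is *$\theta$-centered* if it is $\theta$-regular, $|w|\le1/\theta$, and for every simplex $T$ all barycentric coordinates of $c_T$ are at least $\theta$. It is *centered* if this holds for some $\theta>0$.

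**Remark 2.5 (Stability).** The barycentric coordinates $\beta_v$ of $c_T$ are the unique solution of the linear system

$$\sum_v\beta_v=1,\qquad \sum_v\beta_v|u-v|^2-w(u)\ \text{ is the same for all vertices }u\text{ of }T. \tag{2.4}$$

For given $\theta$ and dimension, the data range over a compact set. So a $\theta$-centered complex stays $\theta/2$-centered under small changes of the edge lengths, with a tolerance that depends only on $\theta$ and the dimension.

Our aim is the following statement.

> $(C_d)$ Every regular complex of dimension at most $d$ has a centered subdivision.

### 2.2. Some Properties of Centered Complexes

The first two lemmas pass from centered complexes to ordered path complexes and back.

**Lemma 2.6 (Subdivision at the centers).** *Let $K$ be centered. The simplices $[c_{F_0},\dots,c_{F_m}]$ with $F_0\subsetneq\dots\subsetneq F_m$ in $K$ form a regular subdivision $\operatorname{sd}K$. It is an ordered path complex for $r(c_F)=\dim F$.*

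*Proof.* Each center is interior to its simplex, so this is a subdivision. By (2.3) the leg $c_{F_i}-c_{F_{i-1}}$ is orthogonal to $F_{i-1}$, which contains all earlier legs. Its length lies between $\theta^2$ and $1/\theta$. ∎

**Lemma 2.7 (Ordering).** *Given $\theta$ and $N$ there are $\delta,\eta,\theta'>0$ with the following property. Let $K$ be $\theta$-regular with ranks in $\{0,\dots,N\}$. Suppose that the edge lengths of each simplex, sorted by rank, are within $\eta$ of those of a path simplex. Then $w(v)=\delta^{1+r(v)}$ makes $K$ $\theta'$-centered.*

*Proof.* Consider an exact path simplex with leg lengths in $[\theta/2,2/\theta]$ and ranks $r_0<\dots<r_m$. By (2.2) its center has

$$t_i=\frac12+\frac{\delta^{1+r_{i-1}}-\delta^{1+r_i}}{2|e_i|^2}.$$

For $\delta\le1/2$ the fraction lies between two positive multiples of $\delta^{1+r_{i-1}}$, with factors depending only on $\theta$. For small $\delta$ we get $1>t_1>\dots>t_m>0$, with gaps bounded below in terms of $\theta,N,\delta$. Now use (2.1), and then choose $\eta$ by Remark 2.5. ∎

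We write $\tau*\rho$ for the simplex spanned by $\tau$ and $\rho$.

**Lemma 2.8 (Needle).** *Given $\theta$, $C$ and the dimension, there are $M,L_0>0$ such that the following holds for $L\ge L_0$. Let $\tau$ be a simplex of a $\theta$-centered complex. Let $p$ be a weighted point in a Euclidean space containing $\tau$, with*

$$\big||p-v|^2-L^2\big|\le C\ \text{ for all vertices }v\text{ of }\tau,\qquad |w(p)-L^2+M|\le C.$$

*Then the center of $\tau*p$ has barycentric coordinate at least $M/(8L^2)$ at $p$, and at least $\theta/2$ at the other vertices.*

*Proof.* Terms $O(1)$ are independent of $M$ and $L$. Write $p=q+n$ with $q\in\operatorname{aff}\tau$ and $n\perp\tau$. The differences $|q-v|^2-|q-v'|^2$ are bounded and $\tau$ is regular. Hence $q$ has bounded distance from $\tau$, and $|n|^2=L^2+O(1)$.

By (2.3) the center is $c_\tau+\lambda n$, where

$$R_\tau+\lambda^2|n|^2=|c_\tau-q|^2+(1-\lambda)^2|n|^2-w(p).$$

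Thus $2\lambda|n|^2=M+O(1)$. Fix $M$ so large that the right side lies in $[M/2,2M]$. For large $L$ we then have $M/(8L^2)\le\lambda\le2M/L^2$.

The center equals $c_\tau-\lambda q+\lambda p$. Its coordinates are $\lambda$ at $p$ and $\beta_v(c_\tau)-\lambda\beta_v(q)$ at $v$. The latter are at least $\theta/2$ for large $L$. ∎

**Lemma 2.9 (Layer).** *Let $K$ be centered, and let $K'$ and $K''$ be centered subdivisions of $K$, each with its own weights. For some $L$, the product $|K|\times[0,2L]$ has a centered triangulation that refines the prisms $F\times[0,2L]$, $F\in K$. Its ends are $K'$ and $K''$, with their given weights.*

*Proof.* Put $K'$ at height $0$ and $\operatorname{sd}K$ at height $L$. In order of increasing dimension, triangulate $F\times[0,L]$ as the cone from $(c_F,L)$ over $(F\times\{0\})\cup(\partial F\times[0,L])$. Apart from those of $K'$, the simplices are

$$\tau*[p_0,\dots,p_m],\qquad p_i=(c_{F_i},L),\qquad \tau\subset F_0\subsetneq\dots\subsetneq F_m,$$

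where $\tau\in K'$ or $\tau$ is empty. Give $(c_F,L)$ the weight

$$R_F+L^2-M+\delta^{1+\dim F},\qquad 0<\delta\le1/2.$$

The numbers $R_F$ are bounded, so Lemma 2.8 provides $M$ and $L$, independent of $\delta$, that work for all simplices $\tau*p_0$. The center $z$ of $\tau*p_0$ then has barycentric coordinates bounded below. Let $\lambda$ be its coordinate at $p_0$. If $\tau$ is empty, then $z=p_0$ and $\lambda=1$.

By (2.3) the legs $e_i=p_i-p_{i-1}$ are orthogonal to each other and to $\tau*p_0$, and $R_{F_i}-R_{F_{i-1}}=|e_i|^2$. The computation (2.2) shows that the center of the whole simplex is $z+\sum t_ie_i$ with

$$t_i=\frac{\delta^{1+\dim F_{i-1}}-\delta^{1+\dim F_i}}{2|e_i|^2}.$$

At the vertices of $\tau$ it has the same coordinates as $z$. At $p_0,\dots,p_m$ it has the coordinates $\lambda-t_1,\ t_1-t_2,\dots,t_m$. These are bounded below once $\delta$ is fixed small enough.

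The orthogonality also bounds the volumes below, and each simplex of $K$ contains boundedly many simplices of $K'$. So the triangulation is regular. Treat $|K|\times[L,2L]$ symmetrically with $K''$, using common values of $M,L,\delta$. ∎

### 2.3. Meshes on Curved Spaces

The induction passes through curved pieces of a complex. Constants in $O(\cdot)$ and lower bounds $c>0$ may depend on earlier choices. They never depend on the mesh size $h$ or on the position in the space.

**Definition 2.10 (Space).** A *fan* is a union of sets of the form
$$\mathbb R^j\times\{x\in[0,\infty)^n: x_i=0\text{ for }i\notin I\}$$
with fixed $j,n$. The sets of this form that it contains are its *faces*.

A *space* is a metrizable set covered by charts onto bounded, relatively open subsets of fans. The transition maps preserve faces and are smooth on each face. The faces carry Riemannian metrics that agree on common subfaces and under transition maps. We require the following uniform bounds.

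- The numbers $j+n$ are bounded, and each chart meets boundedly many others.
- For some $r_0>0$, every point has, in some chart, distance at least $r_0$ from the *rim*, the relative boundary of that chart.
- The transition maps, the metrics and their inverses have bounded derivatives of each order.

A regular complex is a space, with barycentric coordinates on open vertex stars as charts. So are compact Riemannian manifolds with corners, and products of spaces.

**Definition 2.11 (Cut and Slab).** A continuous function is *admissible* if it satisfies two conditions. On the faces it is smooth, with uniformly bounded derivatives of each order. At every point its gradient, taken in any face through that point, is tangent to the smallest such face.

A *cut* of a space $Y$ is a decomposition $Y=A\cup B$ into closed sets that has the form $A=\{u\le0\}$, $B=\{u\ge0\}$ on a uniform neighborhood of $\Sigma=A\cap B$. Here $u$ is admissible on that neighborhood and $|\nabla u|\ge c$.

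A *slab* is a space $\Sigma\times[\alpha,\beta]$ with a metric $\nu^2dt^2+g_t$, where $\nu$ is a positive function and the $g_t$ are metrics on $\Sigma$.

Sums and products of admissible functions are admissible. If $|\nabla u|\ge c$, then $u$ can locally replace one coordinate along the smallest face. So $A$, $B$ and $\Sigma$ are spaces. The flow of $\nabla u/|\nabla u|^2$ preserves faces, and it identifies a region filled by flow lines between two levels of $u$ with a slab.

**Definition 2.12 (Mesh).** A *mesh* on $Y$ is a sequence of simplicial complexes $K_h$ with vertices in $Y$, given for all sufficiently small $h=2^{-k}$. Adjacent vertices have distance $O(h)$. In every chart, outside an $O(h)$-neighborhood of the rim, the corresponding straight simplices lie in faces, have heights at least $ch$, and triangulate the chart.

We measure each edge in some chart, with the metric at one endpoint. The mesh is *centered* if the disjoint union of the rescaled complexes $h^{-1}K_h$ is equipped with weights that make it centered. A space with a centered mesh is *centerable*.

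The choices affect edge lengths only by $O(h^2)$. By Remark 2.5 this is irrelevant for small $h$.

**Lemma 2.13 (Moving vertices).** *Consider a triangulation of a fan whose simplices lie in faces and have diameter $O(h)$ and heights at least $ch$. For some $\delta>0$, it remains such a triangulation when each vertex is moved by at most $\delta h$ within the smallest face containing it.*

*Proof.* Interpolate the motion linearly to a map $H$. It sends each face into itself. Faces are convex, and on them $H-\mathrm{id}$ has Lipschitz constant $O(\delta)<1/2$. So $H$ is injective and proper on each face. By induction on the dimension, $H$ maps the boundary of the face onto itself. By invariance of domain, the image of the interior is open and closed in the interior. Hence $H$ is a homeomorphism of the fan. ∎

The lemma applies locally. On a ball of radius $O(h)$, a transition map agrees up to $O(h^2)$ with its face-wise linearization at a point of the smallest nearby face. It therefore suffices to check Definition 2.12 in one chart near each point. For the same reason, meshes on adjacent pieces that agree on the common faces form a mesh on the union.

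To subdivide a mesh, we subdivide the complexes $K_h$ and place each new vertex by its barycentric coordinates in any chart. The subdivision is *rational* if these coordinates have a common denominator independent of $h$. It then has finitely many affine types, so it is again a mesh.

A *deformation* is a family of meshes $K^t$, $0\le t\le1$, with the same combinatorics, whose vertices move within their faces with speed $O(h)$. Rational subdivisions and deformations generate an equivalence relation.

**Lemma 2.14 (Equivalence of meshes).** *Every space has a mesh, and any two meshes on it are equivalent.*

*Proof.* Color the charts with finitely many colors so that charts of one color are disjoint. In each chart let $V$ be the set of points at distance at least $r_0$ from the rim. These sets cover the space.

Let $K,K'$ be meshes. We treat the colors in turn, doing the following in all charts of the current color.

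1. Move each vertex of $K$ and $K'$ at distance at least $r_0/2$ from the rim to a nearest point of $\delta h\,\mathbb Z^{j+n}$, with a fixed rule for ties. Rounding preserves faces, so for small $\delta$ this is a deformation by Lemma 2.13.
2. Divide each simplex of $K$ within distance $r_0/4$ of $V$, together with its faces, into its intersections with the simplices of $K'$. Do the same with the roles exchanged.
3. In both meshes, cone every cell from the mean of its vertices over its subdivided boundary, in order of increasing dimension.

The simplices in step 2 are lattice simplices of bounded size. Up to translation and scaling they intersect in finitely many ways. Thus steps 2 and 3 give rational subdivisions, and these agree on a uniform neighborhood of $V$.

The procedure is local and symmetric in $K$ and $K'$. So the meshes still agree where they agreed before, except in a boundary zone of width $O(h)$. After the last color they agree everywhere.

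For existence, suppose that $K$ has been built on a uniform neighborhood of the sets $V$ of the earlier colors. Apply the same steps to $K$ and to the Kuhn triangulation $K'$ of $h\mathbb Z^{j+n}$, restricted to the fan. Carry out step 2 only where both are defined. After discarding an $O(h)$ boundary zone of $K$, the two agree on their overlap near $V$. Hence $K'$ extends $K$ over a neighborhood of $V$. ∎

### 2.4. Compatibility of Centered Meshes

In this subsection we fix $d\ge2$ and assume $(C_{d-1})$.

**Lemma 2.15 (Any two centered meshes are compatible).** *Let $\Sigma$ be a space of dimension at most $d-1$ with two centered meshes. For some constant $\Lambda$, there is a centered mesh on the metric products $\Sigma\times[0,\Lambda h]$ whose ends are the given meshes with their weights.*

*Proof.* Call two centered meshes *linked* if the conclusion holds for them. By reflecting and stacking, this relation is symmetric and transitive.

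(a) A centered mesh is linked with itself and with each of its centered subdivisions. This is Lemma 2.9 for the disjoint union of the complexes $h^{-1}K_h$.

(b) A centered mesh is linked with every mesh that has the same weights and arises by moving its vertices at most $\delta h$ within their faces, if $\delta$ is small. Indeed, link the mesh with itself, move the vertices at one end, and use Lemma 2.13 and Remark 2.5.

(c) Let $K$ be any mesh on $\Sigma$. By $(C_{d-1})$ it has a centered subdivision. Round the barycentric coordinates of the new vertices to a sufficiently fine lattice. The result is rational and still a centered subdivision, by Remark 2.5 and the proof of Lemma 2.13 applied to the simplices of $K$.

Two centered rational subdivisions of $K$ have a common rational subdivision, namely the barycentric subdivision of their overlay. By $(C_{d-1})$ they have a common centered subdivision, so they are linked by (a). Thus $K$ determines a class $[K]$ of linked meshes. If $K$ is centered, then $K\in[K]$ by (a).

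(d) A rational subdivision of $K$ determines the same class as $K$. Now let $K^t$ be a deformation. Fix $t$ and a centered rational subdivision of $K^t$. For $t'$ near $t$, the same barycentric coordinates and weights give a centered rational subdivision of $K^{t'}$. It is linked with the first by (b). So $[K^t]$ is locally constant in $t$, hence constant.

By Lemma 2.14 all meshes determine the same class. ∎

**Corollary 2.16 (Gluing).** *If $Y=A\cup B$ is a cut, $\dim Y\le d$, and $A$ and $B$ are centerable, then $Y$ is centerable.*

*Proof.* The flow of $\nabla u/|\nabla u|$ gives a collar $\Sigma\times(-r,r)$ with metric $dt^2+g_\Sigma+O(|t|)$. Link the traces on $\Sigma$ of the two meshes by Lemma 2.15.

Push the mesh of $B$ away from $\Sigma$ by $t\mapsto t+\Lambda h\,\psi(t)$, where $\psi$ is a fixed cutoff with $\psi(0)=1$. Insert the linking mesh into the gap. Vertices and weights match at both ends, and all edge lengths change by a factor $1+O(h)$. Remark 2.5 applies. ∎

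**Lemma 2.17 (Products).** *Let $(Y_1,g_1)$ and $(Y_2,g_2)$ be spaces of dimension at most $d-1$. Then every space $Y_1\times Y_2$ with a metric $\alpha_1^2g_1+\alpha_2^2g_2$ is centerable, where $\alpha_1,\alpha_2$ are positive functions on the product.*

*Proof.* By Lemma 2.14, $(C_{d-1})$ and Lemma 2.6, each $Y_i$ has a mesh with ranks $r_i\le d-1$ that is an ordered path complex up to errors $O(h^2)$ in the lengths.

Triangulate each product of two simplices by the chains of the product order on pairs of vertices. This staircase triangulation restricts to the staircase triangulation on every face. The rankings are global, so the result is conforming. Put $r(v_1,v_2)=r_1(v_1)+r_2(v_2)$, which increases strictly along every chain.

The legs of a maximal chain are the legs of the two factors, interleaved. Legs from different factors are orthogonal. Legs from the same factor stay orthogonal up to $O(h)$ in angle, since the $\alpha_i$ vary by $O(h)$ on a simplex. Lemma 2.7 applies to the rescaled complexes for small $h$. ∎

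**Corollary 2.18 (Slabs).** *Every slab of dimension at most $d$ is centerable.*

*Proof.* Fix $t_0\in[\alpha,\beta]$ and take a ranked mesh on $(\Sigma,g_{t_0})$ as in the last proof. Divide a subinterval $[a,b]$ into equal parts of length between $h$ and $2h$, with ranks alternating between $0$ and $1$.

The regularity constants of the staircase mesh on $\Sigma\times[a,b]$ do not depend on $[a,b]$. After rescaling, its simplices are within $O(|a-t_0|+|b-t_0|+h)$ of path simplices. By Lemma 2.7, $\Sigma\times[a,b]$ is centerable whenever $[a,b]$ lies in a small neighborhood of $t_0$.

By compactness, $[\alpha,\beta]$ can be divided into finitely many such intervals. Join the pieces by Corollary 2.16. ∎

## 3. Algorithm

Let $X$ be a regular complex. Near an interior point of a simplex $F$, it is isometric to $\mathbb R^{\dim F}\times C_F$, where $C_F$ is the cone of directions normal to $F$.

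**Definition 3.1 (Standard critical point).** A critical point $p$ of an admissible function $f$ is *standard* if a ball about $p$ is isometric to a ball about the origin in a product of cones $C_1\times C_2$, with

$$f(x,y)=f(p)-|x|^2+|y|^2 .$$

It is an *extremum* if one cone is a point, and a *saddle* otherwise. The *box* of size $\varepsilon$ at a saddle is $\{(x,y):(|x|,|y|)\in\varepsilon P\}$, where

$$P=\{(a,b)\in[0,\infty)^2:\ |a^2-b^2|\le1,\ ab\le1\}.$$

**Algorithm 3.2 (Centered subdivision of a regular complex $X$ of dimension $d\ge2$).**

1. Choose a function $f$ with standard critical points (Lemma 3.4) and a small $\varepsilon>0$.
2. Remove the open balls of radius $\varepsilon/2$ about the extrema, and call the rest $X^\circ$.
3. Cut $X^\circ$ at the levels $s\pm\varepsilon^2$ for each critical value $s$. Cut out the box of size $\varepsilon$ at each saddle.
4. Construct centered meshes on the boxes (Lemma 3.5) and on the remaining slabs. This calls the algorithm in lower dimensions. Join the meshes by Corollary 2.16.
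5. Fix a small $h$, make all simplices straight in $X$, and fill each hole with the cone from its extremum.

**Theorem 3.3.** *Statement $(C_d)$ holds for every $d$. For $d\ge2$, Algorithm 3.2 produces a centered subdivision.*

*Proof.* For $d\le1$ take $w=0$. Let $d\ge2$, assume $(C_{d-1})$, and ignore isolated vertices. We use Lemmas 3.4 and 3.5, which are proved below.

*The pieces.* Choose $\varepsilon$ so that $3\varepsilon^2$ is smaller than all gaps between critical values, and so that the balls of radius $4\varepsilon$ about the critical points are disjoint and standard.

For consecutive critical values $s<s'$, the gradient is bounded below on $\{s+\varepsilon^2\le f\le s'-\varepsilon^2\}$. So this set is a slab. Nothing lies below the lowest cutting level or above the highest, because the gradient flow would then make $f$ unbounded.

Consider $W=X^\circ\cap\{|f-s|\le\varepsilon^2\}$. Each extremum with value $s$ contributes a separate spherical shell, which is a slab. Near a saddle with value $s$, the gradient of $|x|^2|y|^2$ is orthogonal to $\nabla f$. This function is therefore admissible on $W$ and constant along flow lines. Its level $\varepsilon^4$ defines a cut that separates the boxes from the rest of $W$. The rest consists of flow lines from level $s-\varepsilon^2$ to level $s+\varepsilon^2$, on which the gradient is bounded below. It is a slab too.

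All pieces are centerable by Corollary 2.18 and Lemma 3.5. There are finitely many critical values, so finitely many applications of Corollary 2.16 give a centered mesh on $X^\circ$.

*Straightening.* Away from the holes, $X$ has charts that are affine on every face. There the straight simplices triangulate $X$.

Let $S$ be the sphere bounding the hole at $p$. Central projection from $p$ onto flat cross-sections gives charts of $S$, and in these charts the trace of the mesh is a triangulation. Hence the simplices $\tau*p$, with $\tau$ in the trace, triangulate a polyhedral neighborhood $Q$ of $p$.

Continue the mesh temporarily across $S$ by staircase layers over its trace, and pass to the affine charts. The straight simplices triangulate a neighborhood of $S$, and the subcomplex $\partial Q$ separates the temporary simplices from the original ones. So the original simplices fill exactly the outside of the sets $Q$. Step 5 therefore yields a subdivision of $X$.

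*Centering.* Straightening changes lengths by $O(h^2)$, so the mesh remains centered. After rescaling by $1/h$, all vertices on $S$ have distance $L=\varepsilon/(2h)$ from $p$. Give $p$ the weight $L^2-M$. For small $h$, Lemma 2.8 applies to all simplices $\tau*p$. Fix one such $h$ and scale back. All bounds are uniform over $X$, so the subdivision is centered. ∎

### 3.1. Choice of the Function

We use two standard facts of Morse theory [18]. A smooth function without critical points near a closed set can be made a Morse function without changing it near that set. Near a nondegenerate critical point, it is a constant plus a sum of signed squares in suitable coordinates.

After a reflection, this change of coordinates preserves orientation. It then agrees near the point with a diffeomorphism of small support. Composing with that diffeomorphism, we obtain the normal form in *orthonormal* coordinates, without creating new critical points.

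**Lemma 3.4 (Morse function).** *Every regular complex has a bounded admissible function $f$ with finitely many critical values. Its critical points are standard in balls of a common radius, and*

$$|\nabla f|\ge c\,\min\{1,\operatorname{dist}(\cdot,\operatorname{Crit}f)\}.$$

*Proof.* We construct such a function on a uniform neighborhood of the $k$-skeleton, with all critical points on the skeleton. For $k=0$ take the squared distance to the nearest vertex.

Let $f$ be given on the $r$-neighborhood of the $(k-1)$-skeleton, with $r$ small. Place each $k$-simplex $F$ isometrically in a fixed ball of $\mathbb R^k$. Write $F_s$ for the set of its points at distance at least $s$ from $\partial F$. By admissibility and regularity, the gradient of $f|_F$ is bounded below on $F_{r/10}\setminus F_r$.

*Extension over $F$.* By the facts above, there is a smooth $f_F$ on $F$ that equals $f$ outside $F_{r/2}$. It has finitely many critical points in $F_{r/2}$, each in orthonormal normal form.

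To make these choices uniform, let $F'$ be another $k$-simplex, with given function $f'$. Suppose that its vertices are within $r/100$ of those of $F$, and that $f'$ is $C^1$-close to $f$ on $F_{r/3}\setminus F_{r/2}$. Take a cutoff $\psi$ that is $0$ outside $F_{r/3}$ and $1$ on $F_{r/2}$, and put

$$f_{F'}=(1-\psi)f'+\psi f_F .$$

Its gradient is bounded below in the transition zone. The required closeness depends only on $r$ and on the previous bounds.

By the Arzelà–Ascoli theorem, finitely many functions $f_F$ serve in this way for all $k$-simplices. We obtain uniform bounds, a common radius for the normal forms, and finitely many critical values. On every $k$-simplex $F$, we have $f_F=f$ outside $F_{r/4}$.

*Extension off $F$.* For small $\rho$, the tubes $F_{r/10}\times\{y\in C_F:|y|<\rho\}$ are disjoint subsets of $X$ carrying the product metric. Take a cutoff $\chi$ that is $0$ outside $F_{r/8}$ and $1$ on $F_{r/5}$. On each tube define the new function as

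$$(1-\chi(x))\,f(x,y)+\chi(x)\big(f_F(x)+|y|^2\big).$$

It is admissible, because $f$, $|y|^2$ and all smooth functions of $x$ are. It restricts to $f_F$ on $F$.

Near a critical point of $f_F$ in the tube we have $\chi=1$. So this point is standard, with $C_1=\mathbb R^j$ and $C_2=\mathbb R^{k-j}\times C_F$, where $j$ is its index. Away from these points the gradient is bounded below on $F_{r/10}$, and hence on the tube if $\rho$ is small.

Keep $f$ outside the tubes, and restrict to a neighborhood of the $k$-skeleton of radius much smaller than $\rho$. This completes the induction. ∎

### 3.2. Choice of the Mesh near a Saddle

**Lemma 3.5 (Boxes).** *Let $\dim X\le d$ and assume $(C_{d-1})$. The disjoint union of the boxes at the saddles is centerable.*

*Proof.* Scale so that $\varepsilon=1$, and write $a=|x|$, $b=|y|$. Put $d_i=\dim C_i\ge1$, so that $d_1+d_2\le d$. Since $P$ is symmetric, we may assume $d_1\le d_2$. All boxes are treated simultaneously. Lemma 2.17 allows this, because a disjoint union of products is a union of components of one product.

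*Case $d\ge3$.* Here $d_1+1\le d-1$. Let $\chi$ be a smooth nondecreasing function that is $0$ for $a\le1/2$ and $1$ for $a\ge3/4$. Put

$$u=a^2-\chi(a)\,b^2.$$

Choose $0<\beta<1/4$ so small that $\partial_au>0$ for $a>0$ and $b\le2\beta$. Let $\gamma$ be the gradient line of $u$ that starts as the segment $b=\beta$, $0\le a\le1/2$. Along it, $a$ increases and $0<b\le\beta$. It ends on the side $a^2-b^2=1$ of $P$. This side is a level of $u$, so $\gamma$ meets it at a right angle.

Near $\gamma$, let $v(a,b)$ be the starting height of the gradient line through $(a,b)$. Then $v=b$ for $a\le1/2$, and $\nabla v\perp\nabla u$. So $v(|x|,|y|)-\beta$ is admissible and defines a cut of the box.

On the part above $\gamma$, the coordinate $b$ is bounded below. Let $S_2$ be the unit sphere of $C_2$. Polar coordinates in $y$ identify this part with $Z\times S_2$, where $Z\subset C_1\times\mathbb R$ consists of the corresponding pairs $(x,b)$. The metric is $g_Z+b^2g_{S_2}$. Both factors have dimension at most $d-1$, so Lemma 2.17 applies.

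Cut the part below $\gamma$ at $a=1/4$. The inner piece is $\{|x|\le1/4\}\times\{|y|\le\beta\}$, and Lemma 2.17 applies again. The outer piece consists of gradient lines of $u$ from $u=1/16$ to $u=1$, so it is a slab. Corollaries 2.18 and 2.16 finish this case.

*Case $d=2$.* Both cones are finite unions of rays. A box therefore consists of copies of $P$, joined along the sides $a=0$ and $b=0$. We construct one ranked mesh on $P$ and use it on all copies.

Let $O=(0,0)$, $A=(1,0)$ and $E=(1,1)$. Let $B$ be the corner at which $a^2-b^2=ab=1$. Then $P$ consists of the curved triangles $OAB$ and $OEB$ and their mirror images in the diagonal.

The curved side of $OAB$ bounds the convex set $D=\{a>0,\ a^2-b^2\ge1\}$. The curved side of $OEB$ bounds the convex set $D=\{a>0,\ ab\ge1\}$. Outside $D$, the distance $s$ to $D$ and the arc length position $\sigma$ of the nearest point are orthogonal coordinates, smooth up to $\partial D$. The side $OA$, respectively $OE$, is a normal line of $D$, so $\sigma$ is constant on it.

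Both coordinates have nonvanishing derivative along the segment $OB$. For $s$, this holds because $s$ is convex along the segment and $OB$ enters $D$ transversally at $B$. For $\sigma$, a vanishing derivative would put $OB$ on a normal line. But $OB$ has direction $B=(a,b)$, whereas the two normals at $B$ have directions $(a,-b)$ and $(b,a)$.

Reparametrize $s$ by the number $t_1$ with $s=s(t_1B)$, and $\sigma$ by the number $t_2$ with $\sigma=\sigma(t_2B)$. The curved triangle becomes $\{1\ge t_1\ge t_2\ge0\}$ with a diagonal metric.

Give the grid point $(ih,jh)$ as its rank the number of odd entries of $(i,j)$. Divide each grid square along the diagonal joining the ranks $0$ and $2$. This triangulates the coordinate triangle. Up to errors $O(h^2)$, its elements are path simplices in rank order.

The meshes and ranks agree on $OB$ by construction and on $OE$ by symmetry. Lemma 2.7 applies. ∎

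## 4. Quality of the Resulting Grids

A polyhedron is a finite union of convex polytopes. It has a finite triangulation, which can be chosen so that finitely many prescribed polytopes in it are subcomplexes.

**Corollary 4.1 (Conforming nonobtuse triangulations).** *Every finite complex $X$ of dimension $d$ has a subdivision that is an ordered path complex with ranks $0,\dots,d$. In particular, every polyhedron in $\mathbb R^d$ has a conforming triangulation into path simplices.*

*If $X$ is $\theta$-regular, the subdivision can be chosen $\theta'$-regular, with at most $N$ simplices in each simplex of $X$. The constants $\theta'$ and $N$ depend only on $\theta$ and $d$.*

*Proof.* A finite complex is regular, so Theorem 3.3 and Lemma 2.6 give the first part.

Suppose that for each $n$ there were a $\theta$-regular complex $X_n$ of dimension $d$ without a $1/n$-centered subdivision. The disjoint union of the $X_n$ would contradict Theorem 3.3. So the centering constant can be chosen uniformly, and Lemma 2.6 gives $\theta'$. Comparing volumes gives $N$. ∎

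If conformity is ignored, this contains the finiteness assertion of Hadwiger's conjecture. Our bound on the number of pieces depends on the shape of the simplex.

**Corollary 4.2 (Nested grids).** *Let $X$ triangulate a polyhedral domain in $\mathbb R^d$. Sort the elements of the grid from Corollary 4.1 by rank and give them type $0$. Then every $d$-th uniform NVB refinement is conforming and consists of path simplices, and these grids are uniformly shape regular. On all of them, the linear finite element stiffness matrix of the Laplacian has nonpositive off-diagonal entries.*

*Proof.* Extend the ranking to an ordering of all vertices. By [1], if all elements have type $0$ and are sorted by one such ordering, then every $d$-th uniform refinement is conforming.

By the bisection rule [1, Section 2.1], a descendant of $[z_0,\dots,z_d]_0$ after $d$ bisections has the form $[m_{d+1},m_d,\dots,m_1]_0$. Here $m_l=(z_{i_l}+z_{j_l})/2$, the first index interval $[i_1,j_1]$ is $[0,d]$, and each subsequent interval drops one end of the previous one. The legs of the descendant are therefore the vectors $\pm e_i/2$, each index occurring once. Iterate, and use Example 2.3 for the signs of the matrix entries. ∎

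In spherical or hyperbolic geometry, $[p_0,\dots,p_m]$ is an orthoscheme if, for each $i$, the geodesic subspaces spanned by $p_0,\dots,p_i$ and by $p_i,\dots,p_m$ are orthogonal.

**Corollary 4.3 (Curved geometries).** *Every space, and in particular every compact Riemannian manifold, has a centered mesh. Every finite complex of spherical simplices, or of compact hyperbolic simplices, has a conforming subdivision into orthoschemes.*

*Proof.* The first claim follows from Lemma 2.14 and Theorem 3.3.

For the second, realize each simplex on the unit sphere ($\kappa=1$) or on the hyperboloid ($\kappa=-1$). Use normalized linear coordinates with respect to the vertices as charts. Straight simplices in these charts are geodesic, so a centered mesh gives a geodesic subdivision.

For a simplex $T$ of this mesh, determine $\tilde c_T=\sum\beta_vv$ with $\sum\beta_v=1$ by requiring that

$$e^{\kappa h^2w(u)/2}\,\kappa\langle\tilde c_T,u\rangle$$

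be the same for all vertices $u$ of $T$. If the edge $uv$ has length $h\ell_{uv}$, then $\kappa\langle u,v\rangle=1-\kappa h^2\ell_{uv}^2/2+O(h^4)$. So the expression equals

$$1+\frac{\kappa h^2}{2}\Big(w(u)-\sum_v\beta_v\ell_{uv}^2\Big)+O(h^4).$$

The system for $\beta$ is thus a small perturbation of (2.4). For small $h$ it has a unique solution, and this solution is positive. Let $c_T$ be the interior point of $T$ on the ray through $\tilde c_T$.

Orthogonal projection onto the linear span of a face $F$ preserves inner products with the vertices of $F$. It therefore sends $\tilde c_T$ to a positive multiple of $\tilde c_F$. Hence $c_F$ is the foot of the perpendicular from $c_T$ to $F$, and the simplices $[c_{F_0},\dots,c_{F_m}]$ are orthoschemes. ∎

## 5. Summary and Outlook

Every polyhedron in any dimension has a conforming triangulation into path simplices, and uniform bisection turns it into a shape regular family of nonobtuse grids. The proof replaces exact right angles by the centering condition. A global ordering of the vertices establishes this condition on products, and a thin layer reconciles any two centered meshes on an interface.

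The construction proves existence and is not meant as a practical mesh generator. Its constants come from compactness arguments and from a recursion over the dimension, and we have not estimated them. It remains to find explicit bounds and to extend the uniform statement of Corollary 4.1 to graded grids.

## References

1. M. Alkämper, F. Gaspoz, R. Klöfkorn, *A weak compatibility condition for newest vertex bisection in any dimension*, SIAM J. Sci. Comput. 40 (2018); arXiv:1711.03141.
2. B. S. Baker, E. Grosse, C. S. Rafferty, *Nonobtuse triangulation of polygons*, Discrete Comput. Geom. 3 (1988).
3. M. Bern, P. Chew, D. Eppstein, J. Ruppert, *Dihedral bounds for mesh generation in high dimensions*, Proc. SODA 1995.
4. C. J. Bishop, *Nonobtuse triangulations of PSLGs*, Discrete Comput. Geom. 56 (2016).
5. J. Brandts, S. Korotov, M. Křížek, J. Šolc, *On nonobtuse simplicial partitions*, SIAM Rev. 51 (2009).
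6. M. N. Broadie, *A theorem about antiprisms*, Linear Algebra Appl. 66 (1985).
7. Yu. D. Burago, V. A. Zalgaller, *Polyhedral embedding of a net*, Vestnik Leningrad. Univ. 15 (1960).
8. J. Cheeger, W. Müller, R. Schrader, *On the curvature of piecewise flat spaces*, Comm. Math. Phys. 92 (1984).
9. P. G. Ciarlet, P.-A. Raviart, *Maximum principle and uniform convergence for the finite element method*, Comput. Methods Appl. Mech. Engrg. 2 (1973).
10. L. Diening, L. Gehring, J. Storn, *Adaptive mesh refinement for arbitrary initial triangulations*, arXiv:2306.02674.
11. H. Edelsbrunner, *Deformable smooth surface design*, Discrete Comput. Geom. 21 (1999).
12. H. Freudenthal, *Simplizialzerlegungen von beschränkter Flachheit*, Ann. of Math. 43 (1942).
13. D. Glickenstein, *Geometric triangulations and discrete Laplacians on manifolds*, arXiv:math/0508188.
14. H. Hadwiger, *Ungelöste Probleme, Nr. 13*, Elem. Math. 11 (1956).
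15. E. Kopczyński, I. Pak, P. Przytycki, *Acute triangulations of polyhedra and $\mathbb R^n$*, Combinatorica 32 (2012).
16. S. Korotov, M. Křížek, *Two-sided bounds for dihedral angle sums of path and 4-ball tetrahedra*, arXiv:2601.08304.
17. M. Lotz, *Hadwiger's classification theorem on the sphere via signed orthoscheme decompositions*, arXiv:2609.17437.
18. J. Milnor, *Lectures on the h-Cobordism Theorem*, Princeton University Press, 1965.
19. J. R. Munkres, *Elementary Differential Topology*, Princeton University Press, 1966.
20. K. Tschirpke, *The dissection of five-dimensional simplices into orthoschemes*, Beiträge Algebra Geom. 35 (1994).
21. E. VanderZee, A. N. Hirani, D. Guoy, V. Zharnitsky, E. Ramos, *Geometric and combinatorial properties of well-centered triangulations in three and higher dimensions*, arXiv:0912.3097.
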